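# Supercritical Tradeoffs for Monotone Circuits with Optimal Exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$ and every $S$ between $N^3$ and $2^{\Omega(N)}$, we construct an $N$-bit monotone function that has a monotone circuit of size $S$, yet requires monotone size $2^{\Omega(N)}$ in depth $S^{1-\varepsilon}/N^2$. Thus any polynomial saving in depth can cost essentially as much as writing out the truth table. The lower bound holds for monotone real circuits, and we prove the same tradeoff for resolution and cutting planes refutations of linear-size 3-CNFs. The hard instances, which we call *countdown formulas*, pass a fault-tolerant counter around an expander.

## 1 Introduction

Every monotone function on $N$ bits has a monotone circuit of depth $O(N)$ and size $O(2^N)$. A size–depth tradeoff is *supercritical* if it shows that small circuits must be far deeper than this. Göös, Maystre, Risse, and Sokolov [GMRS25] found a function of monotone size $N^{O(\log N)}$ for which polynomial depth forces size $\exp(N^{\Omega(1)})$. They left open the question, raised in [GGKS20, FGI+21, FPR22], of a large blow-up at depth $S^{\Omega(1)}$, where $S$ is the size of the small circuit.

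We show that the blow-up can occur at depth almost $S$, that it can be strongly exponential, and that $S$ can be anywhere from polynomial to exponential. All circuits have fanin 2.

**Theorem 1** (Main result for circuits). *For every $\varepsilon>0$ there is a $\delta>0$ such that, for all large $N$ and all $S$ with $N^3\le S\le 2^{\delta N}$, some monotone $f\colon\{0,1\}^N\to\{0,1\}$ satisfies:*

- *(i) $f$ has a monotone circuit of size at most $S$.*
- *(ii) Every monotone circuit for $f$ of depth at most $S^{1-\varepsilon}/N^2$ has size at least $2^{2\delta N}$. This holds even for monotone real circuits.*

The exponent of $S$ in (ii) cannot exceed 1, because the circuit in (i) has depth at most $S$. The exponent $\Omega(N)$ is optimal up to the constant. The earlier tradeoffs compare as follows.

| | Small circuit | Depth restriction | Size forced |
|---|---|---|---|
| [GMRS25] | $N^{O(\log N)}$ | $N^{O(1)}$ | $\exp(N^{\Omega(1)})$ |
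| [dRF+25] | $S=\mathrm{poly}(N)$ | $N^{2.4}$ | $S^{1.4}$ |
| Theorem 1 | any $S\in[N^3,2^{\delta N}]$ | $S^{1-\varepsilon}/N^2$ | $2^{\Omega(N)}$ |

Our $\delta$ tends to zero with $\varepsilon$, and we do not know whether the theorem holds with $\varepsilon=0$.

The same construction works for proofs, whose size we measure in lines.

**Theorem 2** (Main result for proofs). *With the quantifiers of Theorem 1, some 3-CNF $F$ with at most $N$ variables and clauses satisfies:*

- *(i′) $F$ has a resolution refutation of size at most $S$.*
- *(ii′) Every resolution or semantic cutting planes refutation of $F$ of depth at most $S^{1-\varepsilon}/N^2$ has size at least $2^{2\delta N}$.*

### 1.1 New technique: Countdown formulas

Write a *time* from $\{0,\dots,L,\infty\}$ on each vertex of a directed graph with $W$ vertices. Require that sources have time $L$, and that every vertex with time $t$ has an out-neighbour with time $t-1$. This is impossible. A prover finds a violation by following the countdown, which takes about $WL$ states. On an expander, a prover who can remember only a small fraction of the vertices has no substantial shortcut.

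**Encoding the times.** For a blow-up of $2^{\Omega(N)}$, a vertex must occupy only $k=O(\log L)$ symbols and $O(k)$ constraints, and reading a small constant fraction of its symbols must be useless. We encode a time as the state of a fault-tolerant counter, and let each vertex *waive* an $\eta$ fraction of its local constraints. The counter survives the waivers, while an adversary can use them to keep any few symbols unchanged as the time changes.

**Paying for the gadget.** Composing with a constant-size gadget multiplies the number of states by $2^{O(k)}$. To make this negligible we use symbols of $O(b)$ bits for a large constant $b$, so that $k=\Theta((\log L)/b)$. We therefore need a lifting theorem whose gadget does not depend on the alphabet.

**Proof overview.** Section 2 defines the countdown formula $\mathrm{Cd}$, which has $n=\Theta(Wk)$ variables. Throughout, $\eta>0$ is a small enough constant, $W$ is large in terms of $\eta$, and $L\ge W$ is large in terms of $\eta$ and $b$. Sections 3, 4, and 5 prove the next three theorems and define the terms in them.

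**Theorem 3.** *$\mathrm{Cd}$ has a prover strategy of width $4k+O_\eta(1)$ and size $O_{\eta,b}(1)\cdot 2^{O_\eta(k)}\cdot WL^{1+O(\eta)}$.*

Our adversary maintains *safe* assignments. Roughly, an assignment is $t$-safe if she can survive $t$ more rounds, each a Nullstellensatz argument of degree $\gamma n$. A second parameter $K$ bounds the weights she uses.

**Theorem 4.** *There is a $\gamma>0$, depending only on $\eta$, such that the empty assignment of $\mathrm{Cd}$ is $(\lfloor L/W\rfloor-1)$-safe with parameters $\gamma$ and $K=2^{40}$.*

**Theorem 5.** *For every $\gamma\in(0,1)$ and integer $K\ge2$ there are a gadget $g$ and an $n_0$ with the following property. Let $\Phi$ be a constraint system with $n\ge n_0$ variables over arbitrary finite alphabets, whose empty assignment is $t$-safe with parameters $\gamma,K$. Then every protocol for $\Phi\circ g$ of size at most $2^n$ has depth at least $t/401$.*

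Section 6 combines them.

### 1.2 Related work: Monotone circuit complexity

The closest results are [GMRS25] and the concurrent work of de Rezende, Fleming, Janett, Nordström, and Pang [dRF+25]. Both lift a resolution width–depth tradeoff in the framework of Garg, Göös, Kamath, and Sokolov [GGKS20]. The gadgets in that framework are too large for our purpose. Sunflower methods do not suffice either, as they currently stop near $2^{\sqrt N}$ [CKR22, CFM+26].

From [GGKS20] we keep triangle-dags and the bottom-up deletion of rows and columns. The gadget is Sherstov's pattern matrix [She11]. Lifting from Nullstellensatz follows Pitassi and Robere [PR17], who obtained strongly exponential bounds for monotone formulas. Our decomposition of rectangles is related to thickness [RM99] and to nonnegative juntas [GLM+16]. Our Cleaning Lemma is a relative of the removal lemma for product graphs [FR18].

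### 1.3 Related work: Proof complexity and fault tolerance

Supercritical tradeoffs originate in [BBI16, Ber12, Raz16]. For size and depth, the tradeoffs of [FPR22, BT24] are supercritical in the number of variables, and those of [GMRS25, dRF+25] also in the formula size. Li and Zhong [LZ26] recently gave a near-quadratic tradeoff for resolution over parities. Our adversary combines designs [Bus98] with closure arguments on expanders [AR03, AHI05].

The counter uses expander codes [SS96] on Cayley graphs [KW10], and a basis of a group algebra in the style of Jennings [Jen41]. Computing on encoded data is a classical idea; see [Spi96], and [FT26] for recent work on a constant fraction of adversarial faults. We give a direct construction of the one counter we need.

## 2 Countdown Formulas

A *constraint system* has variables $z_1,\dots,z_n$ over finite alphabets $\Sigma_1,\dots,\Sigma_n$, and *axioms*, each a predicate on a designated set of variables. A partial assignment *falsifies* an axiom if all its total extensions do. Its *size* is the number of variables it assigns. We write $\mathrm{dist}$ for Hamming distance and put $\infty-1=\infty$.

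### 2.1 Ingredients

The first ingredient is proved in Appendix A.1.

**Lemma 6** (Clock Lemma). *There is an absolute constant $C$, and for every $\beta>0$ a constant $\Delta_0$, such that the following holds for every integer $b\ge1$ and all large $L$. There are an integer $k$ with $\log L\le bk\le C\log L$, an alphabet $\Gamma$ of size at most $2^{Cb}$, words $s_0,\dots,s_L,s_\infty\in\Gamma^k$, and tests $\mathrm{Step}_1,\dots,\mathrm{Step}_k$ on pairs $(c,c')\in\Gamma^k\times\Gamma^k$, such that:*

- *(K1) Each test reads at most $\Delta_0$ symbols, and each symbol is read by at most $\Delta_0$ tests. Given $c$, at most one value of $c'_i$ is compatible with $\mathrm{Step}_i$.*
- *(K2) For $t\in\{1,\dots,L,\infty\}$, the pair $(s_t,s_{t-1})$ fails at most $\beta k$ tests.*
- *(K3) Let $\beta\le\nu\le1/C$ and $t\le L$. If $\mathrm{dist}(c,s_t)\le2\nu k$ and $(c,c')$ fails at most $\nu k$ tests, then $t\ge1$ and $\mathrm{dist}(c',s_{t-1})\le2\nu k$.*

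The second ingredient is a bipartite graph between *pigeons* and *holes*, with neighbourhoods denoted by $\mathcal N(\cdot)$. Such a graph with $k$ pigeons is an *$\alpha$-expander* if pigeons have degree at most 16, holes have degree at most $1/\alpha$, and $|\mathcal N(U)|\ge14|U|$ for every set $U$ of at most $4\alpha k$ pigeons. The standard random construction gives, for every $\eta>0$, an $\alpha>0$ and $\alpha$-expanders with at most $\eta k$ holes for all large $k$. See [HLW06] for this and the other facts about expanders that we use.

### 2.2 The formula

Fix the following objects.

- The *outer graph* is an $\alpha_0$-expander with pigeon set $[W]$ and at most $W/2$ holes, where $\alpha_0$ is an absolute constant. We identify its holes with a subset of $[W]$ and call the elements of $[W]$ *vertices*. Vertices that are not holes are *sources*.
- The *inner graph* is an $\alpha$-expander with pigeon set $[k]$ and a disjoint set of at most $\eta k$ holes, where $\alpha=\alpha(\eta)$.
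- The clock, and with it $k$, comes from Lemma 6 with $\beta=\min(\eta,\alpha/2)$.
- $\mathcal E$ is a graph on $[k]$ whose degree and edge expansion are positive absolute constants.

Each vertex $v$ owns three kinds of variables.

- A *clock* $c_v\in\Gamma^k$. For a source, $c_v$ is instead the constant $s_L$.
- *Pointers* $q_{v,1},\dots,q_{v,k}\in\mathcal N(v)$.
- A *waiver* $h_{v,j}$ for each inner hole $j$, whose value is $\bot$ or a position $i\in[k]$ adjacent to $j$.

Position $i$ of $v$ is *correct* if $q_{v,i}=q_{v,i'}$ for all $\mathcal E$-neighbours $i'$ of $i$, and $\mathrm{Step}_i(c_v,c_u)$ holds for $u=q_{v,i}$. It is *waived* if $h_{v,j}=i$ for some $j$. The system $\mathrm{Cd}$ has one axiom for each pair $(v,i)$:

$$\text{position } i \text{ of } v \text{ is correct or waived.}$$

The number of variables satisfies $Wk\le n\le3Wk$. Let $\Delta$ bound the number of variables in an axiom, the number of axioms containing a variable, and the degrees in the outer graph. Note that $\Delta$ depends on $\eta$ but not on $b$.

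## 3 Upper Bound

We use prover strategies in the sense of [Pud00]. A *strategy* is a rooted dag whose nodes are labelled by partial assignments, called states. The root is empty. An inner node either queries a variable, with one child for each value, or forgets some variables. Each leaf assigns all variables of some axiom and falsifies it. The *size* is the number of nodes, and the *width* is the largest size of a state.

*Proof of Theorem 3.* Suppose that at most $\eta k$ positions have a pointer that differs from that of an $\mathcal E$-neighbour. By edge expansion, one pointer value then occupies all but $O(\eta k)$ positions. Choose $\nu=O(\eta)$ so that these remaining positions, together with any $\eta k$ others, number at most $\nu k$. For small $\eta$ we have $\beta\le\nu\le1/C$.

A *base node* $(v,t,c)$, where $t\le L$ and $\mathrm{dist}(c,s_t)\le2\nu k$, remembers only that $c_v=c$. The root is $(v,L,s_L)$ for a source $v$. From a base node the prover does the following. As soon as an axiom is falsified, he queries its remaining variables and stops.

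1. Query all waivers and pointers of $v$. If no axiom is falsified, every position that is not waived agrees with its $\mathcal E$-neighbours. Hence there is a $u$ such that all but $\nu k$ positions are not waived and point to $u$. Call these positions *binding*.
2. Query $c_u$ symbol by symbol. By (K1), at a binding position all answers but at most one falsify an axiom.
3. If no axiom has been falsified, then $(c_v,c_u)$ fails at most $\nu k$ tests. By (K3), $t\ge1$ and $(u,t-1,c_u)$ is a base node. Forget everything else and move there.

Since $t$ decreases, this is a dag. Its width is at most $4k+\Delta$. There are at most $W(L+1)2^k|\Gamma|^{2\nu k}$ base nodes. Each is followed by a tree with $O_{\eta,b}(1)\cdot2^{O_\eta(k)}|\Gamma|^{\nu k}$ nodes. The size bound follows from $|\Gamma|^k\le L^{C^2}$. ∎

## 4 Lower Bound

### 4.1 Safe assignments

A *signed distribution* $\Lambda$ on a finite set is a family of real weights with sum 1. Its *norm* is the sum of their absolute values. We write $\Lambda(\varphi)$ for the weighted sum of a function $\varphi$, and $\Lambda(\rho)$ for the total weight of the extensions of a partial assignment $\rho$. Signed distributions compose like ordinary ones, and bounds on their norms multiply.

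**Definition 7** (Safety). Fix $\gamma$ and $K$, and let $\rho$ have size at most $\gamma n$. It is *$0$-safe* if it falsifies no axiom. It is *$(t+1)$-safe* if there is a signed distribution $\Lambda$ of norm at most $K^n$ on its total extensions such that every $\rho'$ of size at most $\gamma n$ with $\Lambda(\rho')\ne0$ is $t$-safe.

A subassignment of a $t$-safe assignment is $t$-safe. A $(t+1)$-safe assignment is $t$-safe, because $\Lambda(\rho)=1$.

We use truncated inclusion–exclusion twice. For a finite set $V$ and $r\ge0$, define

$$\mathsf m_{V,r}(\varphi)=\sum_{T\subseteq V,\ |T|\le r}\ \sum_{E\subseteq T}(-1)^{|T\setminus E|}\varphi(E).$$

If $\varphi(E)$ depends only on $E\cap U$ for some $U$ of size at most $r$, then the inner sum vanishes unless $T\subseteq U$. Hence

$$\mathsf m_{V,r}(\varphi)=\varphi(V).\tag{1}$$

In particular, $\mathsf m_{V,r}$ is a signed distribution on sets of size at most $r$. Its norm is at most $3^{|V|}$.

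### 4.2 Placing pigeons

**Lemma 8.** *Take an $\alpha$-expander with $k\ge1/\alpha$ pigeons, some of which may also be holes. For every set $H_0$ of at most $\alpha k$ holes there is a set $U_0$ of at most $|H_0|$ pigeons, containing every $v$ with $\mathcal N(v)\subseteq H_0$, for which the following holds.*

*Call the pigeons outside $U_0$, and the holes outside $H_0\cup U_0\cup\mathcal N(U_0)$, free. For each set $Z$ of free pigeons there is a signed distribution $\pi_Z$, of norm at most $2^{18k}$, on partial maps $p$ from free holes to adjacent free pigeons, such that:*

- *(a) If $|Z|\le\alpha k$, every map in the support of $\pi_Z$ has image $Z$.*
- *(b) For every set $H$ of at most $\alpha k$ holes there is a set $\mathrm{cl}(H)$ of at most $|H|$ free pigeons, containing every free $v$ with $\mathcal N(v)\subseteq H$, such that $\pi_Z(\varphi)=\pi_{Z\cap\mathrm{cl}(H)}(\varphi)$ for all $Z$, whenever $\varphi(p)$ depends only on the chains $u,p(u),p(p(u)),\dots$ with $u\in H$.*

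*Proof.* Let $U_0$ be a largest set of at most $4\alpha k$ pigeons with $|\mathcal N(U_0)\setminus(H_0\cup U_0)|\le12|U_0|$. Expansion gives $|U_0|\le|H_0|$. By maximality, every nonempty set $U$ of at most $2\alpha k$ free pigeons has more than $12|U|$ free neighbours. In particular, no free pigeon has all its neighbours in $H_0$. As degrees are at most 16, more than $8|U|$ of these free neighbours are *unique*, that is, adjacent to just one member of $U$. From now on we consider only free pigeons and holes.

Given $H$, call a set $U$ of at most $2\alpha k$ pigeons *trapped* if all its unique neighbours lie in $H\cup U$. Then $|U|\le|H|/7$. So the union of two trapped sets is trapped, and we let $\mathrm{cl}(H)$ be the largest one.

For $|U|\le\alpha k$, let $\pi^0_U$ give weight $(-1)^{|\mathrm{dom}\,p|-|U|}$ to each map $p$ with image $U$. We claim that, for $\varphi$ as in (b),

$$\pi^0_U(\varphi)=\pi^0_{U\cap\mathrm{cl}(H)}(\varphi).\tag{2}$$

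If $U\not\subseteq\mathrm{cl}(H)$, then $U\cup\mathrm{cl}(H)$ is not trapped, so it has a unique neighbour $u\notin H\cup U\cup\mathrm{cl}(H)$. The pigeon $v$ adjacent to $u$ lies outside $\mathrm{cl}(H)$, since that set is trapped. Chains that start in $H$ stay inside $H\cup U$, so $\varphi$ ignores $p(u)$. Toggling the membership of $u$ in $p^{-1}(v)$ therefore cancels all terms except those with $p^{-1}(v)=\{u\}$. These sum to $\pi^0_{U\setminus\{v\}}(\varphi)$, and (2) follows by induction.

Taking $H=\emptyset$ shows that the weights of $\pi^0_U$ sum to 1. Its norm is at most $2^{16k}$. To define $\pi_Z$, draw $U$ from $\mathsf m_{[k],\alpha k}$ and then $p$ from $\pi^0_{U\cap Z}$. By (1), $\pi_Z=\pi^0_Z$ when $|Z|\le\alpha k$, which gives (a). Equations (1) and (2) give (b). ∎

### 4.3 The adversary strategy

Put $\kappa=\alpha/(6\Delta)$ and $\kappa'=\kappa/(6\Delta^2)$. A total assignment is *$t$-regular* if every clock is within distance $\kappa k$ of some $s_\tau$ with $\tau\ge t$, possibly $\tau=\infty$. A vertex is *heavy* for a set $J$ of variables if it owns more than $\kappa'k$ of them.

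Let $|J|\le\gamma_1n$, where $\gamma_1=\gamma_1(\eta)>0$ is small enough for all applications of Lemma 8 below. Apply the lemma to the outer graph, taking for $H_0$ the out-neighbours of the heavy vertices. The resulting set $U_0$ contains all heavy vertices. Put $P=H_0\cup U_0\cup\mathcal N(U_0)$. For each $v\notin U_0$, apply the lemma to the inner graph, starting from the waivers of $v$ that lie in $J$. This gives a set $U_v$ of at most $\kappa'k$ positions.

The *closure* $\bar J$ consists of:

- the variables in $J$;
- all variables owned by vertices in $U_0$, and the clocks of the vertices in $P$;
- the variables of all axioms $(v,i)$ with $v\notin U_0$ and $i\in U_v$.

We have $|\bar J|=O_\eta(|J|)$. Every axiom $(v,i)$ with $v\in U_0$ or $i\in U_v$ lies inside $\bar J$. For $v\notin U_0$, the waivers of $v$ outside $\bar J$ are exactly its free inner holes. Finally,

$$\kappa'k+(\Delta+1)\cdot\kappa'k\cdot\Delta\le\kappa k/2.\tag{3}$$

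Thus $\bar J$ contains at most $\kappa k/2$ pointers of each $v\notin U_0$, and at most $\kappa k/2$ clock symbols of each $v\notin P$.

**Lemma 9** (Design Lemma). *Let $W\le t\le L$, and let $z^*$ be a $t$-regular assignment that satisfies all axioms inside $\bar J$. There is a signed distribution $\Lambda$ of norm at most $2^{40n}$ on $(t-W)$-regular assignments that agree with $z^*$ on $\bar J$, with the following property. If $\rho$ has size at most $\gamma_1n$, assigns all variables of an axiom, and falsifies it, then $\Lambda(\rho)=0$.*

*Proof.* Copy $z^*$ on $\bar J$, and choose the other variables in three stages.

*Stage 1: times.* Draw $p$ from the outer distribution $\pi_Z$, where $Z=[W]\setminus U_0$. Sources get time $\tau_v=L$. Each other vertex of $P$ gets a time $\tau_v\ge t$ that witnesses the regularity of $z^*$.

The remaining vertices are the free holes. For such a vertex $u$, follow the chain $u,p(u),\dots$. If it reaches a source or a vertex of $P$, say $v$ after $j$ steps, put $\tau_u=\tau_v-j$. Otherwise put $\tau_u=\infty$. All times are at least $t-W$, and $p(u)=v$ implies $\tau_u=\tau_v-1$.

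The *intended* clock of $u$ is $s_{\tau_u}$. The intended value of every pointer of $v$ is the least element of $p^{-1}(v)$, or a fixed default if there is none.

*Stage 2: clocks and pointers.* Independently for each $v\notin U_0$, draw $E_v$ from $\mathsf m_{[k],\kappa k/2}$. The unassigned clock symbols and pointers of $v$ get fixed default values at the positions in $E_v$, and their intended values elsewhere. By (3), the result is $(t-W)$-regular.

*Stage 3: waivers.* For each $v\notin U_0$, let $Z_v$ be the set of incorrect positions of $v$ outside $U_v$. Independently draw the free waivers of $v$ from its inner distribution $\pi_{Z_v}$, using $\bot$ where the map is undefined.

The norm is at most $2^{18W}(3^k2^{18k})^W\le2^{40n}$.

Now let $\rho$ falsify the axiom $(v_0,i_0)$. We may assume $v_0\notin U_0$ and $i_0\notin U_{v_0}$, since otherwise the axiom always holds. Let $V_1$ consist of $v_0$ and the vertices that are heavy for $\mathrm{dom}\,\rho$, and put $V_2=V_1\cup\mathcal N(V_1)$. We compute $\Lambda(\rho)$ by summing over the stages in reverse order.

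Summing over Stage 3 gives one factor for each $v\notin U_0$. For $v\in V_1$, this factor depends only on variables owned by $V_2$. For $v\notin V_1$, Lemma 8(b) shows that it depends only on the correctness of at most $\kappa'k$ fixed positions of $v$. By the count in (3), we are left with a function that reads at most $\kappa k/2$ variables of each vertex outside $V_2$.

By (1), in Stage 2 we may therefore replace $E_v$ by $[k]$ for every $v\notin V_2$. This erases the intended values of those vertices. Hence $\Lambda(\rho)=\pi_Z(\varphi)$, where $\varphi(p)$ depends only on the intended values in $V_2$. These are determined by the chains from the set $H$ of holes in $V_2\cup\mathcal N(V_2)$. We have

$$|H|\le17^2(1+3\gamma_1W/\kappa')\le\alpha_0W.$$

So $\Lambda(\rho)=\pi_{\mathrm{cl}(H)}(\varphi)$, and $v_0\in\mathrm{cl}(H)$.

Fix $p$ in the support of $\pi_{\mathrm{cl}(H)}$. By Lemma 8(a), the intended pointer $u$ of $v_0$ has $p(u)=v_0$, so $\tau_u=\tau_{v_0}-1$. In every outcome of Stage 2, the clocks of $v_0$ and $u$ and the pointers of $v_0$ differ from $s_{\tau_{v_0}}$, $s_{\tau_u}$, and $u$ in at most $3\kappa k$ places altogether. By (K2),

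$$|Z_{v_0}|\le\beta k+3\kappa\Delta k\le\alpha k.$$

Stage 3 then waives all of $Z_{v_0}$, again by Lemma 8(a). Thus the axiom $(v_0,i_0)$ holds in every outcome, and $\varphi(p)=0$. ∎

### 4.4 Proof of Theorem 4

Choose $\gamma\le\gamma_1/2$ so that $|J|\le\gamma n$ implies $|\bar J|\le\gamma_1n$. Call an assignment $\rho$ to such a set $J$ *$t$-good* if it has a $t$-regular extension that satisfies all axioms inside $\bar J$. The empty assignment is $L$-good, since $\bar\emptyset=\emptyset$.

Let $\rho$ be $t$-good with $W\le t\le L$, and take $\Lambda$ from the Design Lemma. Since $\Lambda(\rho)=1$, for each axiom some extension of $\rho$ to its variables has nonzero weight. Hence $\rho$ falsifies no axiom.

Similarly, suppose $\rho'$ has domain $J'$ of size at most $\gamma n$ and $\Lambda(\rho')\neq0$. Some extension of $\rho'$ to $\bar{J'}$ has nonzero weight. This extension satisfies all axioms inside $\bar{J'}$ and extends to a $(t-W)$-regular assignment. So $\rho'$ is $(t-W)$-good.

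By induction on $j$, every $(j+1)W$-good assignment is $j$-safe, as long as $(j+1)W\le L$. ∎

## 5 Lifting

### 5.1 Protocols and the gadget

The *unary encoding* of a system $\Phi$ has Boolean variables $u_{i,\sigma}$ for $\sigma\in\Sigma_i$. It has a clause $\bigvee_\sigma u_{i,\sigma}$ for every $i$, and a clause $\bigvee_i\neg u_{i,\rho_i}$ for every falsifying assignment $\rho$ to the variables of an axiom.

Let $g\colon\mathcal X\times\mathcal Y\to\{0,1\}$. In the problem $\Phi\circ g$, Alice holds $x=(x_1,\dots,x_n)$ with $x_i\in\mathcal X^{\Sigma_i}$, and Bob holds $y$ with $y_i\in\mathcal Y^{\Sigma_i}$. They seek a clause falsified by $u_{i,\sigma}=g(x_{i,\sigma},y_{i,\sigma})$. We call $x$ a *row* and $y$ a *column*, and measure sets of rows or columns uniformly.

A *triangle* is a set $\{(x,y):\ell(x)<\ell'(y)\}$ for real functions $\ell,\ell'$. A *protocol* is a rooted dag of outdegree at most 2 whose nodes carry triangles [GGKS20]. The root carries all pairs. The triangle of an inner node is covered by those of its children. All pairs at a leaf falsify a common clause.

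A pair $(U,V)$ of random variables is *hypercontractive* if $\mathbb E[f(U)f'(V)]\le\|f\|_{10/9}\|f'\|_{10/9}$ for all $f,f'\ge0$. For functions with values in $[0,1]$, this gives

$$\mathbb E[f(U)f'(V)]\le(\mathbb Ef\cdot\mathbb Ef')^{0.9}.\tag{4}$$

The *correlation* of the pair is the $L^2$ operator norm of $f\mapsto\mathbb E[f(U)\mid V]$ on functions of mean zero. Both hypercontractivity and upper bounds on correlation are preserved under independent products.

**Lemma 10** (Gadget Lemma). *For every $\lambda>0$ there is a gadget $g$, with $|\mathcal X|\ge1/\lambda$ a power of two and $\mathcal Y$ a Boolean cube, such that each $g(x,\cdot)$ is a literal. For each bit there is a Markov chain $x-\xi-\zeta-y$ under which $g(x,y)$ equals that bit, and:*

- *(G1) $x$ and $y$ are uniform, and the laws of $(x,\xi)$ and of $(y,\zeta)$ do not depend on the bit.*
- *(G2) The pairs $(x,\xi)$ and $(y,\zeta)$ have correlation at most $\lambda$. Hence $(x,y)$ has correlation at most $\lambda^2$.*
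- *(G3) The following pairs are hypercontractive: $(x,y)$; $((\xi,\zeta),(x,y))$; $(\xi,y)$ given any value of $x$; and $(\zeta,x)$ given any value of $y$.*

The proof is in Appendix A.2. For a total assignment $z$, let $\mathbb E_z$ refer to independent chains for all $(i,\sigma)$, where the bit is 1 exactly when $\sigma=z_i$. We group these chains by $i$, so that (G1)–(G3) hold for each $(x_i,\xi_i,\zeta_i,y_i)$. The alphabet sizes play no further role.

Let $n$ be large, and put

$$d=\lfloor\gamma n/4\rfloor,\qquad Q=(12K)^n.$$

Fix $\lambda=\lambda(\gamma,K)<1/2$ with $(2\lambda)^{d/2}\le Q^{-1000}$, and take $g$ from Lemma 10.

### 5.2 Pieces

A nonnegative function $f$ of one coordinate is *smooth* if $\|f\|_2\le\lambda^{-1/2}\,\mathbb Ef$. A nonnegative function of several coordinates is *flat* if, for each coordinate, fixing the earlier ones arbitrarily and averaging over the later ones leaves a smooth function. Smooth functions form a convex cone, and hence so do flat functions.

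**Definition 11** (Pieces). A *cell* on $J\subseteq[n]$ is a function $\phi(x,\xi_J)\in[0,1]$ such that, for every $\xi_J$, the function $x_{[n]\setminus J}\mapsto\mathbb E[\phi\mid\xi_J,x_{[n]\setminus J}]$ is flat. Its *mass* at $\xi_J$ is $\bar\phi(\xi_J)=\mathbb E[\phi\mid\xi_J]$. Bob's cells $\psi(y,\zeta_J)$ are defined in the same way.

A *piece* is a pair $(\phi,\psi)$ of cells on $J$ together with an assignment $\rho$ to $J$, called its *label*. Its *weight* is $\mathbb E_z[\bar\phi\,\bar\psi]$, which is the same for all $z\supseteq\rho$. Its *support* is $A\times B$, where $A$ and $B$ are the rows and columns on which $\phi$ and $\psi$ do not vanish identically.

For a set $T$ of pairs, let $\omega_t(T)$ be the largest weight of a piece supported in $T$ whose label is $t$-safe and has size at most $2d$. Empty maxima are zero. Note that $\omega_t(T)$ does not increase with $t$.

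After a mild reweighting, a piece has the same expectation under all extensions of its label.

**Lemma 12.** *Let $(\phi,\psi)$ be a piece of weight $w$ with label $\rho$ on $J$. For each $z\supseteq\rho$ there is a random variable $\Theta_z\in[2^{-n},2^n]$ such that:*

- *(a) $\mathbb E_z[\Theta_z\phi\psi]=w$. In particular, $\mathbb E_z[\phi\psi]\le2^nw$.*
- *(b) Let $I\supseteq J$, and let $f(x,\xi_I)$ and $f'(y,\zeta_I)$ take values in $[0,1]$. Then $z\mapsto\mathbb E_z[\Theta_zff']$ is pointwise within $4^n(2\lambda)^d$ of a sum of functions that each depend on $z_I$ and at most $d$ further variables.*

*Proof.* Factor the flat function $\mathbb E[\phi\mid\xi_J,x_{[n]\setminus J}]$ as $\bar\phi\prod_{i\notin J}p_i$. Here $p_i$ is the conditional density of $x_i$ given $\xi_J$ and the earlier coordinates outside $J$, taken to be 1 where undefined. It is smooth and has mean 1. Define $p_i'$ likewise for Bob.

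Let $\mathsf P_i$ be the conditional expectation operator from Bob's $i$th coordinate to Alice's under $z_i$, and put

$$\theta_i=\langle p_i,\mathsf P_ip_i'\rangle-1=\langle p_i-1,\ \mathsf P_i(p_i'-1)\rangle.$$

By (G2), the two vectors on the right have norms at most $\lambda^{-1/2}$ and $\lambda^{3/2}$. So $|\theta_i|\le\lambda$. Put $\Theta_z=\prod_{i\notin J}(1+\theta_i)^{-1}$. Conditioning on $(\xi_J,\zeta_J)$ and integrating out the coordinates from last to first gives (a).

For (b), write $(1+\theta_i)^{-1}=1+\theta_i'$ with $\theta'_i=\sum_{j\ge1}(-\theta_i)^j$. Rescale the two vectors above to have norm at most $\sqrt\lambda$, and take direct sums of their tensor powers. This expresses $\theta_i'$ as the inner product of a vector determined by Alice's data and one determined by Bob's data and $z_i$. Both have squared norm at most $2\lambda$.

For $i\notin I$, split $\mathsf P_i$ into the plain expectation, which does not depend on $z_i$, and an operator of norm at most $\lambda^2$. For $i\in I$, the operator from functions of $(y_i,\zeta_i)$ to functions of $(x_i,\xi_i)$ has norm at most 1.

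Expanding both products gives at most $4^n$ terms. Suppose a term takes $\theta'_i$ for $i\in I_1$ and the small operator for $i\in I_2$. Then it depends only on $z_{I\cup I_1\cup I_2}$. Since $L^2$ operator norms are unchanged for vector-valued functions, its absolute value is at most $(2\lambda)^{|I_1|+|I_2|}$. Discard the terms with $|I_1|+|I_2|>d$. ∎

Next, every rectangle splits into pieces whose weights decay with the size of the label.

**Lemma 13.** *For every rectangle $A\times B$ and every $J_0\subseteq[n]$, the indicator $1_{A\times B}$ is a sum of at most $3^n$ products $\phi\psi$, called parts. In each part, $\phi$ and $\psi$ are cells on a disjoint union $J_0\cup J'$, they do not depend on $\xi_{J_0}$ or $\zeta_{J_0}$, and they have weight at most $(2\lambda)^{|J'|/2}$ under every label.*

*Proof.* There is one part for each pattern $\pi\in\{*,\mathsf A,\mathsf B\}^{[n]\setminus J_0}$, and $J'$ is the set of its non-$*$ coordinates. Start with $f_n=1_A$ and $f'_n=1_B$, and process $i=n,\dots,1$. If $i\in J_0$, leave both functions unchanged. Otherwise view $f_i$ and $f'_i$ as functions of $x_i$ and $y_i$, with their other arguments fixed. Let $\chi_i$ and $\chi_i'$ indicate the following events.

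| $\pi_i$ | $\chi_i$ | $\chi'_i$ |
|---|---|---|
| $*$ | $f_i$ is smooth | $f_i'$ is smooth |
| $\mathsf A$ | $f_i$ is not smooth | always |
| $\mathsf B$ | $f_i$ is smooth | $f'_i$ is not smooth |

Put $f_{i-1}=\chi_i\,\mathbb E_{x_i}f_i$ if $\pi_i=*$, and $f_{i-1}=\chi_i\,\mathbb E_{x_i\mid\xi_i}f_i$ otherwise. Do the same for Bob. The part is given by $\phi=1_A\prod\chi_i$ and $\psi=1_B\prod\chi'_i$. Given $\pi_{>i}$, exactly one choice of $\pi_i$ has $\chi_i\chi'_i=1$. So the parts sum to $1_{A\times B}$.

To check flatness, let $\pi_i=*$. Fix $\xi_{J'}$, $x_{J_0}$, and $x_{<i}$, and average $\phi$ over the other coordinates after $i$. The result is $f_i\prod_{j\le i}\chi_j$. These indicators do not depend on $x_i$, so the result is smooth in $x_i$. Averaging over the remaining coordinates in $J_0\cup J'$ preserves smoothness. The same applies to $\psi$.

Finally, $\|f_{i-1}\|_2\le\|f_i\|_2$ always holds. If $f$ is not smooth, (G2) gives

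$$\|\mathbb E[f\mid\xi_i]\|_2^2\le(\mathbb Ef)^2+\lambda^2\|f\|_2^2\le2\lambda\|f\|_2^2.$$

So each $i\in J'$ shrinks one player's norm by a factor $\sqrt{2\lambda}$. By Cauchy–Schwarz, the weight is at most $\|f_0\|_2\|f'_0\|_2\le(2\lambda)^{|J'|/2}$. ∎

Safety lets us ignore the parts whose labels are unsafe.

**Lemma 14** (Transfer Lemma). *Let $(\phi,\psi)$ be a piece of weight $w$ with a $(t+1)$-safe label $\rho$ on $J$, where $|J|\le2d$. Let disjoint rectangles $R_1,R_2,\dots$ cover its support, and split each by Lemma 13, using a common set $J_0\subseteq J$. Then*

$$w\le Q\sum_j\bigl(\mu_j+Q^{-1000}\bigr).$$

*Here $\mu_j$ is the maximum of $\mathbb E_z[\phi\psi\,\phi'\psi']$ over all $z\supseteq\rho$ and all parts $\phi'\psi'$ of $R_j$ such that $|J'|\le d$ and $z_{J_0\cup J'}$ is $t$-safe.*

*Proof.* Let $\Lambda$ witness the safety of $\rho$. By Lemma 12(a), $w$ is the sum, over all parts, of $\Lambda$ applied to $z\mapsto\mathbb E_z[\Theta_z\phi\psi\phi'\psi']$. A part with $|J'|>d$ contributes at most $K^n4^n(2\lambda)^{d/2}$.

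Consider a part of $R_j$ with $|J'|\le d$. Those $z$ for which $z_{J_0\cup J'}$ is $t$-safe contribute at most $K^n2^n\mu_j$. For the other $z$, apply Lemma 12(b) with $I=J\cup J'$. Up to an error of $K^n4^n(2\lambda)^d$, their contribution is a linear combination of values $\Lambda(\rho')$, where $\rho'$ has size at most $4d$ and extends an assignment that is not $t$-safe. All these values vanish. Now sum over the at most $3^n$ parts of each rectangle. ∎

When $|J_0|\le d$, Lemma 12(a) gives $\mu_j\le Q\,\omega_t(R_j)$.

### 5.3 Splitting and cleaning

A protocol step can increase $\omega$. We show that deleting a few rows and columns undoes the increase.

**Lemma 15** (Splitting Lemma). *If $T\subseteq T_1\cup T_2$, where $T_1,T_2$ are triangles with $\omega_t(T_i)\le Q^{-300}$, then $\omega_{t+1}(T)\le Q^{-100}$.*

*Proof.* Take a piece counted by $\omega_{t+1}(T)$, with weight $w$ and support $A\times B$. Order the rows so that each column meets $T_1$ in an initial segment. A single row has measure at most $Q^{-1000}$. So we can cut $A$ into at most $r=Q^{140}$ intervals $A_j$, each of measure at most $2/r$.

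Split $A_j\times B$ by columns into a rectangle inside $T_1$, a rectangle disjoint from $T_1$ and hence inside $T_2$, and a mixed rectangle. Each column is mixed for at most one $j$. By (4) and concavity, the quantities $\mu$ of the mixed rectangles sum to at most $(2/r)^{0.9}r^{0.1}\le2Q^{-112}$. The Transfer Lemma with $J_0=\emptyset$ gives

$$w\le Q\bigl(2r\,Q^{-299}+2Q^{-112}+3r\,Q^{-1000}\bigr)\le Q^{-100}.\qquad∎$$

The rows to be deleted are those overused by a greedy choice of cells.

**Lemma 16.** *Let $A_1\subseteq A_2\subseteq\cdots$ be a finite chain of sets of rows, let $J\subseteq[n]$, and let $0<a\le1$. There are a set $E$ of rows of measure at most $Q^{-5}$, and cells $\phi_j$ on $J$ supported in $A_j$, such that:*

- *$\mathbb E[\phi_j\mid x]\le aQ^5$ for every row $x$.*
- *If some cell on $J$ supported in $A_j\setminus E$ has mass at least $a$ at $\xi_J$, then $\bar\phi_j(\xi_J)=a$.*

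*Proof.* Start with $\phi=0$ and maintain the bounds $\bar\phi\le a$ and $\mathbb E[\phi\mid x]\le aQ^5$. Call a row *saturated* if the second bound is tight.

In stage $j$, repeat the following while possible. Find a value $\xi_J$ with $\bar\phi(\xi_J)<a$, and a cell $\phi'$ supported on unsaturated rows of $A_j$ with $\bar\phi'(\xi_J)\ge a$. Add to $\phi(\cdot,\xi_J)$ the largest multiple of $\phi'(\cdot,\xi_J)$ that preserves both bounds. Each step saturates a row or brings a mass up to $a$, so the stage ends. Let $\phi_j$ be the result.

The multipliers used for one $\xi_J$ sum to at most 1. Hence $\phi_j\le1$, and $\phi_j$ is a cell. Let $E$ be the final set of saturated rows. Since $\mathbb E\phi\le a$, its measure is at most $Q^{-5}$. The last property holds because stage $j$ ended. ∎

**Lemma 17** (Cleaning Lemma). *Let $T$ be a triangle with $\omega_t(T)\le Q^{-e}$, where $100\le e\le300$. One can delete a set of rows and a set of columns, each of measure at most $Q^{-4}$, so that the remaining triangle $T'$ has $\omega_{t+2}(T')\le Q^{-e-1}$.*

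*Proof.* Write $T=\{\ell(x)<\ell'(y)\}$. Every nonempty rectangle in $T$ lies in a *threshold rectangle* $\{\ell\le\vartheta\}\times\{\ell'>\vartheta\}\subseteq T$. The row sets of these rectangles form a chain, and so do their column sets.

Apply Lemma 16 to both chains, for every $J$ and every power of two $a\in[Q^{-400},1]$. Delete all the resulting sets $E$. Their total measure on each side is at most $2^n\cdot O(n)\cdot Q^{-5}\le Q^{-4}$.

Suppose that $\omega_{t+2}(T')>Q^{-e-1}$. Apply the Transfer Lemma to a piece witnessing this, with $J_0=\emptyset$ and with its support as the only rectangle. We get a piece $(\phi',\psi')$ in $T'$, of weight at least $Q^{-e-4}$, with a $(t+1)$-safe label $\rho$ on a set $J$ of size at most $d$. Let $R$ be a threshold rectangle that contains its support.

By pigeonholing over the $O(n^2)$ pairs of scales, there are $a$ and $a'$ such that the event

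$$\mathcal D=\{a\le\bar\phi'(\xi_J)<2a\}\cap\{a'\le\bar\psi'(\zeta_J)<2a'\}$$

has probability $\mu$ under $\rho$ with $aa'\mu\ge Q^{-e-5}$. Take the cells that Lemma 16 provides for the two sides of $R$, with parameters $(J,a)$ and $(J,a')$. Multiply them by the indicators of the two events defining $\mathcal D$, and call the results $\phi$ and $\psi$.

Since $\phi'$ and $\psi'$ avoid the deleted sets, $\phi$ and $\psi$ have masses exactly $a$ and $a'$ on these events. So $(\phi,\psi)$ is a piece in $R$ with label $\rho$ and weight $aa'\mu$. By hypothesis this weight is at most $Q^{-e}$, and hence

$$\min(a,a',\mu)\le Q^{-e/3}.\tag{5}$$

Apply the Transfer Lemma to $(\phi,\psi)$ and $R$, now with $J_0=J$. We get an assignment $z\supseteq\rho$ and a part $H=\phi''\psi''$, whose label is $t$-safe and of size at most $2d$, such that

$$\mathbb E_z[\phi\psi H]\ge Q^{-e-7}\qquad\text{and}\qquad\mathbb E_zH\le Q\,\omega_t(T)\le Q^{1-e}.\tag{6}$$

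Condition on all data in the coordinates outside $J$. Then $H$ is a function of $(x_J,y_J)$ alone, so (G3) applies in three ways.

- Given $x_J$, the cell $\phi$ is a function of $\xi_J$ with mean at most $aQ^5$, and $H$ is a function of $y_J$.
- Given $y_J$, the cell $\psi$ is a function of $\zeta_J$ with mean at most $a'Q^5$, and $H$ is a function of $x_J$.
- We have $\phi\psi\le1_{\mathcal D}$, and $1_{\mathcal D}$ is a function of $(\xi_J,\zeta_J)$ with mean $\mu$.

Use (4) in the case selected by (5), and remove the conditioning by Jensen's inequality. This gives

$$\mathbb E_z[\phi\psi H]\le\bigl(Q^{5-e/3}\cdot Q^{1-e}\bigr)^{0.9}=Q^{5.4-1.2e}\le Q^{-e-14},$$

which contradicts (6). ∎

### 5.4 Proof of Theorem 5

Process the nodes of the protocol from the leaves upward. A row or column deleted at one node stays deleted at all later nodes. We maintain that what remains of the triangle of a node of height $j$ has $\omega_{401j}\le Q^{-300}$.

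At a leaf, every $0$-safe label extends to some $z$ whose unary encoding satisfies the clause of that leaf. The leaf's triangle has probability zero under $z$, so $\omega_0=0$ by Lemma 12(a). At an inner node, apply the Splitting Lemma once and the Cleaning Lemma 200 times.

Altogether, the deleted rows have measure at most $200\cdot2^nQ^{-4}\le Q^{-3}$, and so do the deleted columns. Let the root have height $j$, and suppose that $401j+1\le t$. Partition all pairs into three rectangles: the surviving pairs, the pairs in deleted rows, and the rest. Apply the Transfer Lemma to the piece $\phi=\psi=1$, whose empty label is $(401j+1)$-safe. It gives

$$1\le Q\bigl(Q^{-299}+2Q^{-3}+3Q^{-1000}\bigr),$$

which is false. Hence $j\ge t/401$. ∎

## 6 Proofs of Theorems 1 and 2

Let $g$ be the gadget of Theorem 5 for the parameters of Theorem 4, and put $m=|\mathcal X|$. Thus $m$ depends on $\eta$ but not on $b$.

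**The function.** There is one input bit $X_{D,a}$ for each clause $D$ of the unary encoding of $\mathrm{Cd}$ and each choice $a$ of Alice's symbols for the variables of $D$. Alice's string has $X_{D,a}=1$ exactly when $x$ agrees with $a$. Bob's string has $X_{D,a}=0$ exactly when $a$ and $y$ together falsify $D$.

Take the strategy of Theorem 3. For each node with state $\rho$ and each $a\in\mathcal X^{\mathrm{dom}\,\rho}$, we build a gate $G_{\rho,a}$ with two properties:

- it accepts Alice's string whenever $x_{i,\rho_i}=a_i$ for all $i\in\mathrm{dom}\,\rho$;
- it rejects Bob's string whenever $g(a_i,y_{i,\rho_i})=1$ for all $i\in\mathrm{dom}\,\rho$.

At a leaf, an input bit has these properties. At a forgetting step, reuse a gate of the child. At a query to $z_i$, let $D=\bigvee_\sigma u_{i,\sigma}$ and put

$$G_{\rho,a}=\bigvee_{e\in\mathcal X^{\Sigma_i}}\Bigl(X_{D,e}\wedge\bigwedge_{\sigma\in\Sigma_i}G_{\rho\cup\{i\mapsto\sigma\},\ a\cup\{i\mapsto e_\sigma\}}\Bigr).$$

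For Alice, the term $e=x_i$ accepts. For Bob and any $e$, either $X_{D,e}=0$, or $g(e_\sigma,y_{i,\sigma})=1$ for some $\sigma$, and then the corresponding child rejects.

Let $f$ be the function computed at the root. It accepts all of Alice's strings and rejects all of Bob's. A monotone real circuit for $f$ therefore gives a protocol for $\mathrm{Cd}\circ g$ of the same size and depth: a gate carries the pairs for which its value on Alice's string exceeds its value on Bob's.

**The formula.** Write Alice's symbols in binary. For each pair $(D,a)$, take the clause stating that $x$ disagrees with $a$ or that $a$ and $y$ satisfy $D$. This is a clause of constant width, because the gadget is a literal of $y$ once Alice's symbol is fixed. Convert it to 3-CNF using extension variables for the partial disjunctions of Alice's literals and, separately, of Bob's. Call the result $F$.

Every variable of $F$ is now a function of one player's input. So the pairs that falsify a linear inequality form a triangle, and a refutation of $F$ gives a protocol of the same size and depth.

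For the upper bound, replace $G_{\rho,a}$ by the clause stating that some $i\in\mathrm{dom}\,\rho$ has $x_{i,\rho_i}\ne a_i$ or $g(a_i,y_{i,\rho_i})=0$. At a leaf this clause follows from $F$ in constantly many steps. At a query to $z_i$ it follows from $F$ and the children's clauses by resolving over the constantly many variables that belong to $x_i$ and $y_i$. Weakening steps can be eliminated as usual.

**Parameters.** We may assume $\varepsilon\le1/3$. The circuit and the refutation both have size at most

$$O_{\eta,b}(1)\cdot m^{4k}\,2^{O_\eta(k)}\cdot WL^{1+O(\eta)}.$$

First choose $\eta$ so that $L^{O(\eta)}\le L^{\varepsilon/3}$. This fixes $m$. Since $k\le C(\log L)/b$, we can then choose $b$ so that $m^{4k}2^{O_\eta(k)}\le L^{\varepsilon/3}$. For large $L$, the size is at most $WL^{1+\varepsilon}$.

The numbers of inputs, variables, and clauses are at most $C'Wk$ for a constant $C'=C'(\varepsilon)$. Given $N$ and $S$, put

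$$L=\bigl\lfloor(S/N)^{1/(1+\varepsilon)}\bigr\rfloor,\qquad W=\lfloor N/(C'k)\rfloor,$$

and pad $f$ with dummy inputs. Then $WL^{1+\varepsilon}\le S$, which proves (i) and (i′).

We have $L\ge N\ge W$. Since $k\le C\delta N$, a small enough $\delta$ makes $W$ as large as Theorem 4 requires and gives $n\ge Wk\ge3\delta N$. Since $k\to\infty$, we also have $W\le N/2000$ for large $N$. Finally, $L\ge S^{1-\varepsilon}/(2N)$. By Theorems 4 and 5, every protocol of size at most $2^{3\delta N}$ has depth at least

$$\frac{L/W-2}{401}>\frac{S^{1-\varepsilon}}{N^2}.$$

This proves (ii) and (ii′). ∎

## Appendix A. Omitted Proofs

### A.1 Proof of the Clock Lemma

We build a register machine that runs for a long time and whose instructions can be carried out locally on an expander code.

**The group.** The matrices in $\mathrm{SL}_3(\mathbb Z)$ that are congruent to $I$ modulo 2 form a finitely generated group with property (T). Its finite quotients are therefore expanders with respect to a fixed generating set [Lub94]. Let $G$ be its image modulo $2^\ell$. This is a 2-group, and increasing $\ell$ by one multiplies $|G|$ by at most $2^9$. Choose the least $\ell$ with $b|G|>\log L$.

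Take a symmetric generating set that contains $I$ and $h=I+2E_{12}$, and let $a_1,\dots,a_r$ be all words of some fixed length in it. We can arrange that $r$ is a large absolute constant and that the bipartite Cayley graph has second singular value at most $r/100$. Here the edge $(g,j)$ joins the left vertex $g$ to the right vertex $ga_j$. Our $k=r|G|$ positions are these edges.

**The machine.** Registers hold elements of the group algebra $R=\mathbb F_2[G]$. A finite control can load 0 or 1, add one register to another, multiply a register on the left by some $a_j$, branch on whether a register is zero, or halt.

A register that holds a power of $h$ is a counter modulo $2^{\ell-1}$. By the standard simulation of tapes with counters [FMR68], constantly many registers can run any fixed algorithm that uses space $O(\ell)$. Every element of $G$ is a word of length $O(\ell)$ in the generators. So such an algorithm can search through $G$ and multiply a register by any group element.

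List the binary digits of the entries of $g-I$, less significant digits first. Requiring an initial segment of this list to vanish defines a subgroup. After removing repetitions we get a chain $1=G_0<G_1<\dots<G_s=G$ in which every index is 2. Elements $g_i\in G_i\setminus G_{i-1}$ can be found in space $O(\ell)$. For $j\in\{0,1\}^s$, put

$$e_j=(1+g_1)^{j_1}\cdots(1+g_s)^{j_s},\qquad e_j^*=(1+g_s)^{1-j_s}\cdots(1+g_1)^{1-j_1}.$$

The sum $\sigma_i=\sum_{g\in G_i}g$ satisfies $(1+g_i)\sigma_{i-1}=\sigma_{i-1}(1+g_i)=\sigma_i$ and $\sigma_i(1+g_i)=0$. Multiplying from the middle outward gives $e^*_je_j=\sigma_s\ne0$, and $e_j^*e_{j'}=0$ whenever $j<j'$ lexicographically.

So the $e_j$ form a basis of $R$. Moreover, the first nonzero coefficient of $x\in R$ in this basis is at the least $j$ with $e^*_jx\neq0$. The machine can find this $j$ and add $\sum_{j'\le j}e_{j'}$ to $x$. This decrements the binary number formed by the coefficients.

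Treating $b$ registers as one long number gives a machine with $b+O(1)$ registers and $O(b)$ control states that halts after at least $2^{b|G|}-1\ge L$ steps. We keep its last $L+1$ configurations, indexed by the remaining time. We also add an idle configuration, indexed by $\infty$, which is its own successor.

**The code.** Choose binary matrices $H_0,H_1$ with $\lfloor r/3\rfloor$ rows and $r$ columns, such that all their rows together are linearly independent and both kernels have distance at least $r/20$. Random matrices work. Impose the parity checks $H_0$ on the edges at each left vertex, and $H_1$ on the edges at each right vertex.

View a binary word as $w\in R^r$. The checks read $\sum_jH_0(i,j)w_j=0$ and $\sum_jH_1(i,j)w_ja_j=0$, that is, $wM=0$ for a matrix $M$ over $R$. Sending every group element to 1 turns $M$ into a binary matrix of full column rank. The kernel of this map $R\to\mathbb F_2$ is nilpotent, because $G$ is a 2-group. Hence $M$ has an invertible square submatrix of full width.

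We can therefore solve $wM=0$ with one of the other coordinates of $w$ equal to 1. Encode $x\in R$ as the codeword $xw$. This encoding is injective and additive, and left multiplication by $a_j$ permutes its positions.

A symbol of $\Gamma$ consists of one bit for each register and a copy of the control state. Let $s_t$ encode configuration $t$. A vertex *accepts* a word if all registers pass its parity checks and the control states on its edges agree. Put $\epsilon_0=1/(100r)$. We need the following property.

(∗) *If a word differs from an encoded configuration on a set $E$ of at most $\epsilon_0k$ positions, then at least $|E|/2$ positions have a rejecting endpoint.*

Let $U$ be the set of endpoints of $E$. It has at most $|G|/100$ vertices on each side, so the expander mixing lemma gives $|E|\le r|U|/100$. Thus at least $|U|/2\ge|E|/r$ vertices of $U$ meet $E$ in fewer than $r/20$ edges. These vertices reject, and they touch at least $|E|/2$ edges. This proves (∗). It also shows that every nonzero codeword has weight above $\epsilon_0k$.

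**The tests.** Fix a regular expander on $[k]$, of degree depending only on $\beta$, with the following sampling property. For every set of density at least $\epsilon_0$, all but $\beta k$ positions have at least a $3\epsilon_0/4$ fraction of their neighbours in the set.

The test $\mathrm{Step}_i(c,c')$ reads the control state in $c_i$ and fails if that state is halting. Otherwise it computes the $i$th symbol of the next configuration. Loads, additions, and multiplications need only $c_i$ and its $r$ translates. For a branch, the test deems the register nonzero if at least an $\epsilon_0/2$ fraction of the sampled neighbours of $i$ carry a 1. The test passes if $c'_i$ is the computed symbol and both endpoints of $i$ accept $c'$.

Properties (K1) and (K2) are immediate. For (K3), if $t=0$ then at least $(1-2\nu)k>\nu k$ tests fail. So $t\ge1$. The errors in $c$ spoil at most $(1+r+4/\epsilon_0)\cdot2\nu k$ computed symbols beyond the $\beta k$ allowed by (K2). Hence $\mathrm{dist}(c',s_{t-1})=O(\nu k)$, with an absolute constant. For large $C$ this is at most $\epsilon_0k$, and then (∗) improves it to $2\nu k$. ∎

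### A.2 Proof of the Gadget Lemma

Put $p=\sqrt{10/9}$. Call a pair *$p$-hypercontractive* if $\mathbb E[ff']\le\|f\|_p\|f'\|_p$ for all $f,f'\ge0$. This property is also preserved under independent products, by applying it one coordinate at a time.

Consider the *sampling pair* $(\omega,(j,\omega_j))$, where $\omega\in\Omega^s$ and $j\in[s]$ are uniform. For $f$ of mean zero, $\frac1s\sum_jf(j,\omega_j)$ has variance at most $\|f\|_2^2/s$. So the correlation is at most $s^{-1/2}$. The joint density, relative to the product of the marginals, is at most $|\Omega|$.

By Riesz–Thorin interpolation between these two bounds, if $s$ is large in terms of $|\Omega|$, then

$$\mathbb E[ff']\le\mathbb Ef\,\mathbb Ef'+(p-1)\,\|f-\mathbb Ef\|_p\,\|f'-\mathbb Ef'\|_p.$$

Ricard and Xu [RX16] prove that $(\mathbb Ef)^2+(p-1)\|f-\mathbb Ef\|_p^2\le\|f\|_p^2$ for $1<p\le2$. With Cauchy–Schwarz, this shows that the sampling pair is $p$-hypercontractive.

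Choose a large power of two $m_2\ge\lambda^{-2}$, and then a much larger power of two $m_1$. Put

$$\mathcal X=[m_1]\times[m_2]\times\{0,1\},\qquad\mathcal Y=\{0,1\}^{m_1\times m_2},\qquad g((j,l,w),y)=y_{j,l}\oplus w.$$

For a bit $u$, choose $y\in\mathcal Y$, $l_1,\dots,l_{m_1}\in[m_2]$, and $j\in[m_1]$ uniformly and independently. Set

$$\zeta=(l_i,\ y_{i,l_i})_{i\le m_1},\qquad\xi=(l_i,\ y_{i,l_i}\oplus u)_{i\le m_1},\qquad x=(j,\xi_j).$$

This is a Markov chain with $g(x,y)=u$, and (G1) holds. The pair $(\xi,x)$ is a sampling pair, and $(y,\zeta)$ is a product of sampling pairs. This gives (G2).

Given $y$, the pair $(\zeta,x)$ is a sampling pair over $\Omega=[m_2]$. Given $x$, the pair $(\xi,y)$ is a product of sampling pairs over $\Omega=\{0,1\}$ and of one pair whose first member is constant. So both are $p$-hypercontractive, as is $(y,\zeta)$.

Now let $f(\zeta),f'(x,y)\ge0$, and put $F(y)=\mathbb E[f'^p\mid y]$. Conditioning on $y$, and then using Jensen's inequality and the pair $(y,\zeta)$, gives

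$$\mathbb E[ff']\le\mathbb E_y\Bigl[\bigl(\mathbb E[f^p\mid y]\,F(y)\bigr)^{1/p}\Bigr]\le\mathbb E[f^pF]^{1/p}\le\bigl(\|f^p\|_p\,\|F\|_p\bigr)^{1/p}\le\|f\|_{p^2}\|f'\|_{p^2}.$$

Since $\zeta$ determines $\xi$, the pair $((\xi,\zeta),(x,y))$ is hypercontractive. So is $(x,y)$, because $\mathbb E[f(x)f'(y)]=\mathbb E[\mathbb E[f\mid\xi]\,f'(y)]$. ∎
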